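\documentclass[10pt,a4paper,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\step}[1]{\par\smallskip\noindent{\sl #1.}}
\let\ve=\varepsilon
\def\gB{\mathfrak{B}}
\def\W{\mathcal{W}}
\def\E{\mathcal{E}}
\def\Ocal{\mathcal{O}}
\def\lap{\lessapprox}

\title[The trigonometric polynomial on sums of two squares and on primes]
{The trigonometric polynomial on sums of two squares and on primes,
a smaller exponent and an effective bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11L07, Secondary: 11L20, 11M26, 11N25}
\keywords{Sums of two squares, Trigonometric polynomial, Large values}

\begin{document}

\begin{abstract}
Let $S(\alpha;N)$ be the sum of $e(n\alpha)$ over the odd $n\le N$ that are
sums of two coprime squares, and let $(a,q)=1$. When $|q\alpha-a|\le1/q$, we show that
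\[
S(\alpha;N)\ll_\ve N^\ve\bigl(Nq^{-1/2}+N^{63/80}+\sqrt{qN}\bigr).
\]
Ramar\'e and Viswanadham had the exponent $5/6$. Our bound also holds for the
primes, where it improves on the exponent $19/24$ of Maynard, Pandey and
Radziwi\l\l. On adding the recent zero-free half-plane $\Re s>7/8$, we obtain
the effective estimate
\[
\frac{S(\alpha;N)}{N/\sqrt{\log N}}\ll_\ve
\frac1{\varphi(q)}+\frac qN\log\log\frac{3N}q+\frac1{N^{1/8-\ve}}
\]
for all $q\le N$ and $|q\alpha-a|\le N^{-1/2}$.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction and results}

In 1937, I.M.~Vinogradov \cite{Vi} found how to bound the trigonometric
polynomial on the primes unconditionally. In the form given by R.C.~Vaughan
\cite{Va}, his estimate reads
\begin{equation}\label{vino}
\sum_{n\le N}\Lambda(n)e(n\alpha)\ll
\Bigl(\frac N{\sqrt q}+N^{4/5}+\sqrt{qN}\Bigr)(\log N)^4
\end{equation}
when $(a,q)=1$ and $|q\alpha-a|\le1/q$. The middle term rules the generic case,
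where $q$ is close to $\sqrt N$. Its exponent was lowered to $19/24$ in 2026 by
J.~Maynard, M.~Pandey \& M.~Radziwi\l\l\ \cite{MPR}. They used the large value
estimates of L.~Guth \& J.~Maynard \cite{GM}, as extended to characters by
B.~Chen, V.~Gupta \& Y.C.~Li \cite{CGL}. The Generalized Riemann Hypothesis
gives~$3/4$.

Let $b$ be the characteristic function of the set $\gB$ of odd sums of two
coprime squares. It is completely multiplicative, and $b(p)=1$ exactly when
$p\equiv1[4]$. Put
\[
S(\alpha;N)=\sum_{n\le N}b(n)e(n\alpha).
\]
Estimates valid for all bounded multiplicative functions, from
H.L.~Montgomery \& R.C.~Vaughan \cite{MV} to N.~Robles \cite{Ro}, cannot go
below $N/\log N$. By means of sieve identities, O.~Ramar\'e \&
G.K.~Viswanadham proved in \cite[Theorem 1.5]{RV} that
\begin{equation}\label{RVbound}
\frac{S(\alpha;N)}{N/\sqrt{\log N}}\ll_A
\frac1{\varphi(q)}+\sqrt{\frac qN}(\log N)^7+\frac1{(\log N)^A}
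\end{equation}
when $|q\alpha-a|\le(\log N)^{2A+14}/N$ and $q\le N/(\log N)^{2A+14}$, with an
effective constant for $A<1/2$. For large $q$, they rely on an analogue of
\eqref{vino} with the exponent $5/6$, see \cite[Lemma 10.4]{RV}.

The aim of this paper is to bring this exponent below the one of \cite{MPR},
for $\gB$ and for the primes alike, and then to strengthen \eqref{RVbound}.
\medskip

Throughout, $N\ge2$ and $\alpha=\frac aq+\beta$ with $(a,q)=1$. We call
\[
B=q(1+N|\beta|)
\]
the \emph{height} of this approximation. By Dirichlet's theorem, every $\alpha$
has an approximation with $q\le\sqrt N$ and $B\le2\sqrt N$. All the implied
constants in our results are effective.

\subsubsection*{A smaller exponent}
Our first result uses no information on the zeros of $L$-functions.

\begin{thm}\label{Large}
When $B\le2\sqrt N$, we have, for every $\ve>0$,
\[
|S(\alpha;N)|+\biggl|\sum_{n\le N}\Lambda(n)e(n\alpha)\biggr|
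\ll_\ve N^\ve\Bigl(\frac N{\sqrt B}+N^{63/80}\Bigr).
\]
\end{thm}

\begin{cor}\label{LargeCor}
When $|q\alpha-a|\le1/q$, both sums are
$\ll_\ve N^\ve(N/\sqrt q+N^{63/80}+\sqrt{qN})$. In particular, they are
$\ll_{\alpha,\ve}N^{63/80+\ve}$ when $\alpha$ is a quadratic irrational.
\end{cor}

The proofs are given in Section~\ref{ProofLarge}. Notice that $63/80=0.7875$,
while $19/24=0.7916\ldots$ The case $\alpha=\sqrt2$ serves as a benchmark in
\cite[Theorem 1.7]{RV}, where the exponent is $5/6$.

\subsubsection*{An effective bound on the whole circle}
To go below $N/\sqrt B$, we use the following statement from the preprint
\cite[Theorem 1.1]{OAI} of OpenAI, which B.~Liu \cite{Liu} has since slightly
sharpened:
\begin{equation}\label{QRH}
\text{no Dirichlet $L$-function vanishes in the half-plane $\Re s>7/8$.}
\end{equation}
Only the next two results depend on it.

\begin{thm}\label{Global}
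When $B\le2\sqrt N$, we have, for every $\ve>0$,
\[
S(\alpha;N)\ll_\ve\frac{N}{\varphi(q)(1+N|\beta|)\sqrt{\log N}}
+N^\ve\Bigl(\frac{N^{7/8}}{B^{1/5}}+N^{63/80}\Bigr).
\]
Under the Generalized Riemann Hypothesis, the last bracket may be replaced by
$\sqrt{NB}$.
\end{thm}

\begin{cor}\label{GlobalCor}
When $q\le N$ and $|q\alpha-a|\le N^{-1/2}$, we have
\[
\frac{S(\alpha;N)}{N/\sqrt{\log N}}\ll_\ve
\frac1{\varphi(q)}+\frac qN\log\log\frac{3N}q+\frac1{N^{1/8-\ve}}.
\]
\end{cor}

The proofs are given in Section~\ref{ProofGlobal}. This corollary contains
\eqref{RVbound} and makes it effective for every~$A$. The arcs are wider, the
second term is essentially squared and loses its power of $\log N$, and the
third one saves a power of~$N$. The term $1/\varphi(q)$ cannot be improved in
general, by \cite[Lemma 8.1]{RV}.

\subsubsection*{Outline of the proof of Theorem~\ref{Large}}
\begin{enumerate}
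\item Like A.V.~Kumchev \cite{Ku} and the authors of \cite{MPR}, we pass to the
mean value of a product of Dirichlet polynomials over a family of about $B$
characters $\psi(n)=\chi(n)n^{it}$. Classical estimates dispose of all the
products, save those having five factors of length close to $N^{1/5}$.
\item Let $\W$ be the set of $\psi$ at which such a factor $A$, of length $M$,
is large. As in the Hal\'asz--Montgomery method and in \cite{GM}, we study the
largest eigenvalue of a Gram matrix on $\W$. An eigenvector provides a
polynomial $G$ of length $M^2$ whose coefficients are combinations of the
characters $\overline\psi$, for $\psi\in\W$.
\item We do not take the trace of a power of this matrix, as is done in
\cite{GM}. We use $|A|^2$ as an amplifier, in the sense of \cite{DFI}, and
average $|AG|^2$ over the whole family. This leads to the equation
$kn'=\ell n+qj$.
\item Once the coefficient of $n'$ is expanded in characters, the variable $n'$
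disappears and we are left with a congruence modulo~$k$. Since $k\le2M$ and $n$
has size $M^2$, the large sieve handles it efficiently. A similar use of the
large sieve for twisted moments occurs in the work of J.B.~Conrey, A.~Ghosh \&
S.M.~Gonek \cite{CGG}.
\end{enumerate}
The outcome is Lemma~\ref{LV}. In the critical case $B=q=M^{5/2}$, it beats the
mean value theorem once $|A|$ exceeds $M^{11/16}$, while the estimate used in
\cite{MPR} requires $M^{17/24}$.

\subsubsection*{A remaining challenge}
One would like to have the exponent $3/4$ in Theorem~\ref{Large}. We do not
reach it: we cannot exclude five factors of length $M=N^{1/5}$ that all have
size $M^{11/16}$ at $M^{7/4}$ characters. Lemma~\ref{Small} is stated for an
arbitrary zero-free half-plane, so that any progress on \eqref{QRH} may be
inserted. In this connection, J.~Pintz \cite{Pi} refers to a newly announced
proof of the Riemann Hypothesis; we have not examined it and make no use of it.

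\section{Mean values and a smooth character sum}

We write $U\lap V$ when $U\ll_\ve P^\ve V$ for every $\ve>0$, where $P\ge2$ is
the largest of the size parameters present. Let $q\ge1$, $T\ge1$ and $Q=qT$.
A \emph{pair} $\psi=(\chi,t)$ consists of a character $\chi$ modulo $q$ and of a
real number $t$. We put $\psi(n)=\chi(n)n^{it}$ and $\psi_u=(\chi,t+u)$, and
\[
\|F\|_p^p=\sum_{\chi\bmod q}\int_{-T}^T|F(\chi,t)|^p\,dt.
\]
A set $\W$ of pairs is \emph{well-spaced} when $|t|\le T$ on $\W$, and
$|t-t'|\ge1$ for distinct pairs sharing the same~$\chi$. A star restricts a sum
to primitive characters.

\begin{lem}\label{LS}
For $D,Y\ge1$, complex numbers $x_n$ and a well-spaced set $\W$, we have
\begin{gather}
\label{LS1}
\sum_{r\le D}\ \sideset{}{^*}\sum_{\xi\bmod r}
\Bigl|\sum_{n\le Y}x_n\xi(n)\Bigr|^2\ll(D^2+Y)\sum_n|x_n|^2,\\
\label{LS2}
\sum_{\substack{r\le D\\(r,q)=1}}\ \sideset{}{^*}\sum_{\xi\bmod r}\ \sum_{\psi\in\W}
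\Bigl|\sum_{n\le Y}x_n\psi(n)\xi(n)\Bigr|^2\lap(QD^2+Y)\sum_n|x_n|^2.
\end{gather}
The sum over $\W$ may be replaced by $\sum_\chi\int_{-T}^Tdt$.
\end{lem}

These are classical, see \cite[Sections 7.5 and 9.5]{IK}. We refer to the case
$D=1$ of \eqref{LS2} as \emph{the mean value theorem}. We shall twice use the
following inequality, valid for $h\ge0$ and $U\ge1$, and obtained by splitting
$t+u$ dyadically:
\begin{equation}\label{shift}
\int_{-T}^T\int_{-U}^U\frac{h(t+u)}{1+|u|}\,du\,dt
\lap\max_{T\le T'\le T+U}\frac T{T'}\int_{-T'}^{T'}h(t)\,dt.
\end{equation}

We say that $A(\psi)=\sum_{M<\ell\le2M}a_\ell\psi(\ell)$ has \emph{length} $M$.
It is \emph{plain} when $\ell\mapsto a_\ell$ is one of the functions $1$,
$\log$ or $\chi_4$, the non-principal character modulo~4.

\begin{lem}\label{plain}
When $A$ is plain of length $M$, we have $|A|=A'+A''$ with $A',A''\ge0$ and
$\|A'\|_4^4\lap QM^2$. The function $A''$ vanishes for all $\chi$ but at most
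one, for which $A''\lap M/(1+|t|)$.
\end{lem}

\begin{proof}
Let $U$ be a large power of $2QM$. By Perron's formula, shifted to the critical
line, we have uniformly in $y\le2M$
\[
\sum_{\ell\le y}\psi(\ell)\ll\frac{M\,1_{\chi=\chi_0}}{1+|t|}+1
+\sqrt M\int_{-U}^U\frac{|L(\frac12-it-iu,\chi)|}{1+|u|}\,du.
\]
We apply H\"older's inequality, \eqref{shift} and the bound
$\sum_\chi\int_{-T'}^{T'}|L(\frac12+it,\chi)|^4dt\lap qT'$ from
\cite[Chapter 10]{Mo}. The weight $\log$ is handled by partial summation, and
$\chi_4$ by passing to the modulus $4q$.
\end{proof}

From now on, $\xi\sim D$ means that $\xi$ is primitive of conductor
$r\in(D,2D]$.

\begin{lem}\label{smooth}
Let $\omega$ be a smooth function, supported in a fixed bounded interval, with
$\omega^{(i)}\ll_i1$ for every $i\ge0$. Let $J>0$, $D\ge1/2$, $Y\ge1$, and let
$s$ be a positive integer. For $\xi$ primitive modulo $r$, put
\[
E(\xi)=\sum_{\substack{j\neq0\\(j,s)=1}}\overline\xi(j)\omega(j/J)
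-1_{r=1}\frac{\varphi(s)}sJ\int\omega.
\]
When $|x_\ell|\le1$, we have
\begin{align}
\label{sm1}
\sum_{\xi\sim D}|E(\xi)|^2\Bigl|\sum_{\ell\le Y}x_\ell\xi(\ell)\Bigr|^2
&\lap JYD^2+Y^2D,\\
\label{sm2}
\sum_{\xi\sim D}|E(\xi)|^2&\lap D^2\min(J,D).
\end{align}
\end{lem}

\begin{proof}
By M\"obius inversion, $E(\xi)$ is the sum over $\delta|s$ of
$\mu(\delta)\overline\xi(\delta)$ times the same quantity with $(s,J)$ replaced
by $(1,J/\delta)$. Both bounds are non-decreasing in $J$, so we may take $s=1$.
When $D<1$, only $r=1$ occurs, and $E(\xi)\ll\min(1,J)$ is enough. We may thus
assume that $D\ge1$, and also that $J\gg1$, since otherwise $E(\xi)=0$.
Poisson summation gives
\[
E(\xi)=\tau(\overline\xi)\sum_{h\neq0}\xi(h)\int\omega(ry/J)e(-hy)\,dy,
\]
where the Gauss sum has modulus $\sqrt r$. The integral is
$\ll_C\frac Jr(1+|h|J/r)^{-C}$ for every~$C$. Hence $E(\xi)\ll\sqrt D$, and the
terms with $|h|>H=P^\ve D/J$ are negligible. For the other ones, we move the
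integral outside and notice that $y\ll J/D$. We apply \eqref{LS1} to the
product of the sums over $h$ and over $\ell$, each sign of $h$ being treated
separately. By the divisor bound, the left-hand side of \eqref{sm1} is
\[
\lap D\Bigl(\frac JD\Bigr)^2(D^2+HY)HY+1\lap JYD^2+Y^2D.
\]
The case $Y=1$ and the bound $E(\xi)\ll\sqrt D$ give \eqref{sm2}.
\end{proof}

\section{Large values via a complementary divisor}

Here is the estimate on which Theorem~\ref{Large} rests.

\begin{lem}\label{LV}
Let $A$ be of length $M\ge1$, with $|a_\ell|\le1$. If $|A(\psi)|\ge V>0$ on a
well-spaced set $\W$ of $R$ pairs, then
\[
R\lap\frac{M^4}{V^4}+\frac{QM^3}{V^6}+\frac{Q^{1/2}M^6}{V^8}
+\Bigl(\frac{QM^5}{V^8}\Bigr)^{6/7}.
\]
\end{lem}

\begin{proof}
When $M^2\ge Q$, the mean value theorem applied to $A^2$ gives the first term.
When $V\le\sqrt M$, the trivial bound $R\ll Q$ is enough. We assume therefore
that $M^2<Q$, $V>\sqrt M$ and $R\ge1$. We may also set $a_\ell=0$ when
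$(\ell,q)>1$.

\step{Moving to local maxima}
Fix a large $K$. For $(\chi,t)\in\W$, let $t'$ maximize
$|A(\chi,t')|(1+|t'-t|)^{-K}$. Then $|A(\chi,t')|\ge V$ and
$|t'-t|\le(2M)^{1/K}$, and furthermore
$|A(\chi,t'+u)|\le|A(\chi,t')|(1+|u|)^K$ for every real~$u$. We replace $t$ by
$t'$, extract a well-spaced subset and localize $|A|$ dyadically. This divides
$R$ and multiplies $T$ by at most $\Ocal(M^{1/K}\log2M)$, and does not
decrease~$V$. As $K$ is arbitrary, we may assume that
\begin{equation}\label{localmax}
V\le|A(\psi)|,\qquad|A(\psi_u)|\le2V(1+|u|)^K\qquad(\psi\in\W,\ u\in\mathbb R).
\end{equation}
The implied constants may depend on $K$.

\step{The extremal polynomial}
Let $w:\mathbb R\to[0,1]$ be smooth, supported in $[\frac12,5]$ and equal to $1$
on $[1,4]$. Let $\Delta$ be the largest eigenvalue of the matrix with entries
$\sum_nw(n/M^2)\psi(n)\overline{\psi'}(n)$, for $\psi,\psi'\in\W$, and let
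$(c_\psi)$ be a corresponding eigenvector with $\sum|c_\psi|^2=1$. By duality,
we have for every sequence $(x_n)$
\begin{equation}\label{dual}
\sum_{\psi\in\W}\Bigl|\sum_nw(n/M^2)x_n\psi(n)\Bigr|^2
\le\Delta\sum_nw(n/M^2)|x_n|^2.
\end{equation}
On taking for $x_n$ the coefficients of $A^2$, we get
\begin{equation}\label{lower}
RV^4\lap\Delta M^2.
\end{equation}
Our task is to bound $\Delta$ from above. Put
\[
g_n=w(n/M^2)\sum_{\psi\in\W}c_\psi\overline\psi(n),\qquad
G(\psi)=\sum_ng_n\psi(n).
\]
We have $\sum_nw(n/M^2)|\sum_\psi c_\psi\overline\psi(n)|^2=\Delta$. Together
with \eqref{dual} and the definition of $(c_\psi)$, this gives
\begin{equation}\label{propG}
\sum_n|g_n|^2\le\Delta,\qquad\sum_{\psi\in\W}|G(\psi_u)|^2\le\Delta^2,\qquad
G(\psi)=\Delta c_\psi\quad(\psi\in\W).
\end{equation}
The coefficients $f_m=\sum_{\ell n=m}a_\ell g_n$ of $AG$ are supported on the
integers of $[M^3/2,10M^3]$ that are prime to $q$, and
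$\sum|f_m|^2\lap M\Delta$.

\step{Amplification}
Let $\phi\ge0$ be smooth, even, of integral $1$ and supported in
$[-\frac12,\frac12]$. Then $\Phi(t)=\int\phi(x)e^{-ixt}dx$ is $\gg1$ on
$[-1,1]$. The function $t\mapsto M^{-3it}AG(\chi,t)\Phi(t/T)$ has its spectrum
in a fixed bounded interval. By Gallagher's lemma and Plancherel's formula, the
sum of its squared moduli over $1$-spaced points is therefore $\ll$ the square
of its $L^2$-norm. By \eqref{localmax} and \eqref{propG}, we get
\begin{align*}
V^2\Delta^2\le\sum_{\psi\in\W}|AG(\psi)|^2
&\ll\sum_{\chi\bmod q}\int|AG(\chi,t)|^2\Phi(t/T)^2\,dt\\
&=\varphi(q)T\sum_{m\equiv m'[q]}f_m\overline{f_{m'}}\,
\kappa\Bigl(T\log\frac{m'}m\Bigr),
\end{align*}
where $\kappa=2\pi\phi*\phi$ is supported in $[-1,1]$. Let $\Sigma$ be the part
of the last sum with $m'\neq m$. Then
\begin{equation}\label{ampl}
V^2\Delta^2\lap QM\Delta+Q|\Sigma|.
\end{equation}

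\step{Eliminating one variable}
Write $m'=m+qj$ and open $f_{m'}=\sum_{k|m'}a_kg_{m'/k}$. We insert the
definition of $g_{m'/k}$ and use the relation
\[
\psi(m'/k)=\psi(m)\overline\psi(k)(1+qj/m)^{it},
\]
valid since $(k,q)=1$. With $J=M^3/Q$, this gives
\[
\Sigma=\sum_{\psi\in\W}\overline{c_\psi}\sum_{k,m}\overline{a_k\psi(k)}\,f_m\psi(m)
\sum_{\substack{j\neq0\\k|m+qj}}\Omega_t\Bigl(\frac jJ,\frac m{M^3},\frac kM\Bigr),
\]
where
\[
\Omega_t(x,y,z)=w\Bigl(\frac{y+x/T}z\Bigr)\Bigl(1+\frac x{Ty}\Bigr)^{it}
\kappa\Bigl(T\log\Bigl(1+\frac x{Ty}\Bigr)\Bigr),
\]
extended by $0$ when $x\le-Ty$. When $y$ and $z$ lie in fixed compact subsets
of $(0,\infty)$, this function is supported on $x\ll1$, and each of its
derivatives is bounded uniformly in $|t|\le T$. We multiply $\Omega_t/z$ by
smooth cut-offs equal to $1$ for $y\in[\frac12,10]$ and $z\in[1,2]$, and use
Mellin inversion in $y$ and $z$. The transform and its derivatives in $x$ decay
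rapidly, so that
\[
\Sigma\ll\sup_{u,u'\in\mathbb R}\frac{|\Sigma(u,u')|}{(1+|u|+|u'|)^{2K}},
\]
where
\[
\Sigma(u,u')=\sum_{\psi\in\W}\overline{c_\psi}\sum_{k,m}
\frac kM\,\overline{a_k\psi_{u'}(k)}\,f_m\psi_u(m)
\sum_{\substack{j\neq0\\k|m+qj}}\omega_\psi(j/J).
\]
The functions $\omega_\psi$ depend also on $u$ and $u'$, and satisfy the
hypotheses of Lemma~\ref{smooth} uniformly. We now fix $u$ and $u'$.

\step{Characters to the complementary modulus}
As $(k,q)=1$, the condition $k|m+qj$ forces $(k,m)$ to divide $j$. The inner
sum is thus
\[
\sum_{d|(k,m)}\frac1{\varphi(k/d)}\sum_{\xi\bmod k/d}\overline\xi(-q)\,\xi(m/d)
\sum_{j\neq0}\overline\xi(j)\omega_\psi(dj/J),
\]
where only $d=(k,m)$ contributes. We pass to the primitive character inducing
$\xi$, of conductor $r$ say, and write $k=drs$. The sum over $j$ becomes
\[
E_\psi(\xi)+1_{r=1}\frac{\varphi(s)}s\frac Jd\int\omega_\psi,
\]
where $E_\psi$ is the quantity of Lemma~\ref{smooth} for $\omega_\psi$, $s$ and
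$J/d$. For every couple $(k,m)$, the second summand contributes exactly
$\frac Jk\int\omega_\psi$ to the inner sum. Its contribution to $\Sigma(u,u')$ is
\begin{equation}\label{mainterm}
\frac JM\sum_{\psi\in\W}\overline{c_\psi A(\psi_{u'})}\,A(\psi_u)G(\psi_u)\int\omega_\psi
\ll\frac JMV^2\Delta\,(1+|u|+|u'|)^{2K},
\end{equation}
by \eqref{localmax}, \eqref{propG} and Cauchy's inequality. What remains of
$\Sigma(u,u')$ is $\lap\sum_{ds\le2M}\Xi_{d,s}/s$, where, with $D=M/(ds)$,
\[
\Xi_{d,s}=\frac1D\sum_{\psi\in\W}|c_\psi|\sum_{\substack{\xi\sim D\\(r,q)=1}}
|E_\psi(\xi)|\,\Bigl|\sum_{(m,s)=1}f_{dm}\psi_u(m)\xi(m)\Bigr|.
\]
Put $f[d]=(\sum_{d|m}|f_m|^2)^{1/2}$ and define $g[d]$ likewise. By Cauchy's
inequality and the divisor bound, we have
\begin{equation}\label{sumd}
\sum_d\frac{f[d]}{\sqrt d}\lap\sqrt{M\Delta},\qquad
\sum_d\frac{g[d]}{\sqrt d}\lap\sqrt\Delta.
\end{equation}

\step{Large conductors}
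On sorting the products $\ell n$ according to $d_1=(\ell,d)$, the sum over $m$
in $\Xi_{d,s}$ becomes
\[
\sum_{d_1d_2=d}\Bigl(\sum_{(\ell,d_2s)=1}a_{d_1\ell}\psi_u(\ell)\xi(\ell)\Bigr)
\Bigl(\sum_{(n,s)=1}g_{d_2n}\psi_u(n)\xi(n)\Bigr).
\]
For each $\psi$, we use Cauchy's inequality in $\xi$. We treat $E_\psi$ times
the first factor by \eqref{sm1} with $Y=2M/d_1$. We treat the second factor by
\eqref{LS1}, noticing that $D^2\le M^2/d_2$. Since $\sum|c_\psi|\le\sqrt R$, we
obtain
\begin{align}
\Xi_{d,s}&\lap\frac{\sqrt R}D\sum_{d_1d_2=d}
\Bigl(\frac{JMD^2}{dd_1}+\frac{M^2D}{d_1^2}\Bigr)^{1/2}\frac{M\,g[d_2]}{\sqrt{d_2}}\notag\\
\label{first}
&\le\sqrt R\Bigl(\frac{M^3}{\sqrt Q}+\frac{M^2}{\sqrt D}\Bigr)
\sum_{d_1d_2=d}\frac{g[d_2]}{d_1\sqrt{d_2}}.
\end{align}

\step{Small conductors}
We may instead use Cauchy's inequality in $\psi$ and $\xi$ together, followed by
\eqref{sm2} and \eqref{LS2}. As $QJ=M^3$ and $D\ge1/2$, this gives
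\begin{equation}\label{second}
\Xi_{d,s}\lap\min(J/d,D)^{1/2}\Bigl(QD^2+\frac{M^3}d\Bigr)^{1/2}f[d]
\ll M^{3/2}D\,\frac{f[d]}{\sqrt d}.
\end{equation}

\step{Conclusion}
We use \eqref{first} when $D>R^{1/3}$ and \eqref{second} otherwise. By
\eqref{sumd}, we get
\[
\sum_{ds\le2M}\frac{\Xi_{d,s}}s\lap
\sqrt\Delta\,\Bigl(\frac{M^3R^{1/2}}{\sqrt Q}+M^2R^{1/3}\Bigr).
\]
We insert this bound and \eqref{mainterm} in \eqref{ampl}, and reach
\[
V^2\Delta^2\lap M^2V^2\Delta+QM\Delta+Q^{1/2}M^3R^{1/2}\Delta^{1/2}
+QM^2R^{1/3}\Delta^{1/2}.
\]
According to which of these four terms is the largest, \eqref{lower} yields
respectively
\[
RV^4\lap M^4,\quad RV^6\lap QM^3,\quad RV^8\lap Q^{1/2}M^6
\quad\text{or}\quad R^{7/6}V^8\lap QM^5.\qedhere
\]
\end{proof}

We need only the following consequence, which has the strength of a fifth
moment.

\begin{lem}\label{fifth}
In the setting of Lemma~\ref{LV}, assume that $M\gg Q^{1/4}$ and put
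$v=V/\sqrt M$. Then at least one of the following holds:
\[
\text{\rm(a)}\quad Rv^4\lap M^2,\qquad\qquad
\text{\rm(b)}\quad Rv^5\lap Q^{7/8}M^{1/2}.
\]
\end{lem}

\begin{proof}
The mean value theorem gives $Rv^4\lap Q+M^2$ and $Rv^6\lap Q+M^3$. When
$M^2\ge Q$ we have (a), so we may assume that $Rv^4\lap Q$. Notice that
$Q\ll Q^{7/8}M^{1/2}$. When $M\le Q^{3/8}$, the geometric mean of our two
bounds gives $Rv^5\lap Q+Q^{1/2}M^{3/2}$, hence (b).

Let $M>Q^{3/8}$. By Lemma~\ref{LV}, we have either (a) or one of
\[
Rv^6\lap Q,\qquad Rv^8\lap Q^{1/2}M^2,\qquad R^{7/6}v^8\lap QM.
\]
We raise these to the powers $\frac12$, $\frac14$, $\frac3{10}$, and multiply by
$Rv^4\lap Q$ raised to the powers $\frac12$, $\frac34$, $\frac{13}{20}$. This
bounds $Rv^5$ by $Q$, by $Q^{7/8}M^{1/2}$ or by $Q^{19/20}M^{3/10}$, and (b)
holds in each case.
\end{proof}

\section{Character sums on sums of two squares, on average}

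Let us set
\[
\E(x,Q)=x+Q^{1/2}x^{63/80}+Q^{7/8}x^{3/5}+Qx^{1/2}.
\]
Our goal in this section is Lemma~\ref{mean}. We start with its critical case.

\begin{lem}\label{five}
Let $A_1,\dots,A_5$ be of lengths $M_1,\dots,M_5$, with coefficients bounded
by~$1$, and let $X=M_1\cdots M_5$. If $M_iM_j\ll X^{17/40}$ whenever $i\neq j$,
then $\|A_1\cdots A_5\|_1\lap\E(X,Q)$.
\end{lem}

\begin{proof}
The hypothesis gives $X/M_i\ll X^{17/20}$ and $M_i^3X\ll X^{17/10}$, that is
\[
X^{3/20}\ll M_i\ll X^{7/30}.
\]
When $Q\ge X^{3/5}$, we separate the two longest factors from the three others.
Both groups have length $\ll Q$, so Cauchy's inequality and the mean value
theorem give the bound $QX^{1/2}$. We assume henceforth that $Q<X^{3/5}$, so
that $M_i\gg Q^{1/4}$.

We bound the integral over each unit interval by the maximum of the integrand,
and sort the resulting points according to the dyadic size of each $|A_i|$.
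Those at which some $|A_i|$ is below $1/X$ contribute $\Ocal(Q)$. It is
therefore enough to consider $R\ge1$ well-spaced pairs at which
$|A_i|\asymp v_i\sqrt{M_i}$ for every $i$, and to prove that
\[
\Pi=Rv_1\cdots v_5\lap X^{1/2}+Q^{1/2}X^{23/80}+Q^{7/8}X^{1/10}+Q.
\]
For $i\neq j$, the mean value theorem applied to the product of the three other
factors gives
\begin{equation}\label{pair}
\Pi^2\lap Rv_i^2v_j^2\Bigl(Q+\frac X{M_iM_j}\Bigr).
\end{equation}
Lemma~\ref{fifth} assigns a type, (a) or (b), to each index. If all five are of
type (b), a geometric mean gives $\Pi\lap Q^{7/8}X^{1/10}$. If two indices $i$
and $j$ are of type (a), then $Rv_i^2v_j^2\lap M_iM_j$, and \eqref{pair} gives
$\Pi^2\lap QX^{17/40}+X$.

There remains the case of a single index $i$ of type (a). When
$Q\le X^{7/15}$, we multiply the five bounds given by Lemma~\ref{fifth} and get
\[
\Pi\lap R^{1-\frac14-\frac45}M_i^{1/2}Q^{7/10}(X/M_i)^{1/10}
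\ll Q^{7/10}X^{29/150}\le Q^{1/2}X^{43/150}.
\]
This is enough since $43/150<23/80$. When $Q>X^{7/15}$, we let $M_j$ be the
largest of the four other lengths, so that $M_j\ge(X/M_i)^{1/4}\gg X^{23/120}$.
As $M_j^2\ll Q$, we have $Rv_j^4\lap Q$, hence $Rv_i^2v_j^2\lap M_iQ^{1/2}$.
Then \eqref{pair} gives
\[
\Pi^2\lap Q^{3/2}X^{7/30}+Q^{1/2}X^{97/120}\le Q^2+QX^{23/40}.\qedhere
\]
\end{proof}

For a Dirichlet character $\chi$, put $F(s,\chi)=\sum_nb(n)\chi(n)n^{-s}$, and
write $F(s)$ when $\chi$ is the character modulo~1. A comparison of Euler
factors shows that
\begin{equation}\label{square}
F(s,\chi)^2=L(s,\chi)L(s,\chi\chi_4)\Bigl(1-\frac{\chi(2)}{2^s}\Bigr)
\prod_{p\equiv3[4]}\Bigl(1-\frac{\chi(p)^2}{p^{2s}}\Bigr).
\end{equation}

\begin{lem}\label{mean}
For $f=b$ or $f=\Lambda$, and for all $x\ge1/2$, $q\ge1$ and $T\ge1$, we have
\[
\Bigl\|\sum_{x<n\le2x}f(n)\psi(n)\Bigr\|_1\lap\E(x,Q).
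\]
\end{lem}

\begin{proof}
Let $Z(s)=\zeta(s)L(s,\chi_4)$, and let $b_0$ be the sequence of coefficients of
$Z^{1/2}$. By \eqref{square}, we have $b=\rho*b_0$, where $\rho$ is bounded by
$1$ and supported on the squares and their doubles. All the exponents of $x$ in
$\E$ are at least $1/2$, so $\sum_{d\le2x}|\rho(d)|\E(x/d,Q)\lap\E(x,Q)$. We may
therefore treat $b_0$ instead of~$b$. We may also assume that $x$ is large.

\step{A combinatorial identity}
We use the identity of D.R.~Heath-Brown \cite{HB} and a variant of it for a
square root; see S.~Drappeau \& B.~Topacogullari \cite{DT} for related
identities. Let $y=(2x)^{1/10}$. Let $C$ and $C_0$ be the Dirichlet series
$1/\zeta$ and $Z^{-1/2}$ truncated to $n\le y$; their coefficients are bounded
by~$1$. As formal Dirichlet series, we have
\[
-\frac{\zeta'}\zeta=-\zeta'C\sum_{j\ge0}(1-\zeta C)^j,\qquad
Z^{1/2}=ZC_0\sum_{j\ge0}\binom{-1/2}j(ZC_0^2-1)^j.
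\]
Both $1-\zeta C$ and $ZC_0^2-1$ are supported on $n>y$, so only $j\le9$ matters
for $n\le2x$. We expand, localize each variable dyadically, and remove the
condition $x<n\le2x$ by Perron's formula at height $x^3$. By \eqref{shift}, and
since $\E(x,Q)/Q$ is non-increasing in $Q$, it is enough to prove for every $T$
that
\[
\|A_1A_2\cdots A_k\|_1\lap\E(X,Q).
\]
Here $k\ll1$, the factor $A_i$ has length $X^{x_i}$ with $X\asymp x$ and
$\sum x_i=1$, and each factor is either plain, or of length at most $y$ with
coefficients bounded by~$1$. Constant factors are given the exponent $0$, and
we order the factors so that $x_1\ge x_2\ge\cdots\ge0$.

\step{Two balanced blocks}
If a subsum of the $x_i$ lies in $[\frac{17}{40},\frac{23}{40}]$, we split the
product in two blocks of lengths $X_1,X_2\le X^{23/40}$. By Cauchy's inequality
and the mean value theorem, our norm is
\[
\lap\sqrt{X(Q+X_1)(Q+X_2)}\ll QX^{1/2}+Q^{1/2}X^{63/80}+X.
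\]
We assume from now on that no subsum lies in this interval.

\step{Two long factors}
Suppose that $x_1+x_2>23/40$. Then $A_1$ is plain and Lemma~\ref{plain} applies
to it. Either it applies to $A_2$ as well, or $A_2$ has length at most $y$. In
the latter case we set $A_2'=|A_2|$ and $A_2''=0$, and use the mean value
theorem on $A_2^2$. We have
\[
|A_1A_2|\le A_1'A_2'+A_1''|A_2|+|A_1|A_2''.
\]
By trivial bounds, the last two summands contribute $\lap X$. The product
$A_3\cdots A_k$ has length less than $X^{17/40}$. By H\"older's inequality with
exponents $4$, $4$ and $2$, the first summand thus contributes
$\lap(Q+X^{17/40})X^{1/2}\le QX^{1/2}+X$.

\step{Five factors}
Suppose finally that $x_1+x_2<17/40$. The partial sums of $x_3+x_4+\cdots$ have
to jump over $[\frac{17}{40},\frac{23}{40}]$, and they have not done so after
two terms. The term responsible for the jump exceeds $3/20$, hence so do $x_3$,
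$x_4$ and $x_5$. Their sum exceeds $9/20$, and therefore $23/40$. It follows
that $x_1+x_2>23/60$ and that $\delta=\sum_{i\ge6}x_i<1/24$. The subsum
$x_1+x_2+\delta$ is less than $23/40$, and therefore less than $17/40$.

We merge $A_5,\dots,A_k$ in a single polynomial. Its coefficients are $\lap1$,
and we split it in $\Ocal(1)$ dyadic pieces. Lemma~\ref{five} then applies and
ends the proof.
\end{proof}

\section{Approximations of large height. Proof of Theorem~\ref{Large}}
\label{ProofLarge}

On sorting $n$ according to $d=(n,q)$, we find that
\begin{equation}\label{chars}
S(\alpha;N)=\sum_{dk=q}\frac{b(d)}{\varphi(k)}\sum_{\chi\bmod k}
\tau(\overline\chi)\chi(a)\sum_{m\le N/d}b(m)\chi(m)e(dm\beta),
\end{equation}
where $|\tau(\overline\chi)|\le\sqrt k$. For $\Lambda$, the same formula holds
with the term $d=1$ alone, up to an error $\Ocal(\log^2N)$.

\begin{proof}[Proof of Theorem~\ref{Large}]
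We localize $m$ in $(x,2x]$, where $1\le2x\le N/d$, and put $T=1+dx|\beta|$ and
$Q=kT$. We have $Q\le B$ and $x/Q\le N/B$. With $w$ as in the proof of
Lemma~\ref{LV}, Mellin inversion gives, for $m\in(x,2x]$,
\[
e(dm\beta)=\int\gamma(t)m^{it}\,dt,\qquad
\gamma(t)=\frac1{2\pi}\int w(y/x)e(dy\beta)y^{-1-it}\,dy.
\]
The first and second derivative tests give $\gamma(t)\ll T^{-1/2}$. When $|t|/T$
is large enough, two integrations by parts give $\gamma(t)\ll t^{-2}$. Hence
$\gamma(t)\ll T^{-1/2}(1+|t|/T)^{-2}$. We use Lemma~\ref{mean} modulo $k$ with
$T$, $2T$, $4T$, \dots\ Our piece of \eqref{chars} is then
\[
\lap\frac{\E(x,Q)}{\sqrt Q}
\le\frac N{\sqrt B}+N^{63/80}+B^{3/8}N^{3/5}+\sqrt{BN}.
\]
Since $B\le2\sqrt N$ and $\frac3{16}+\frac35=\frac{63}{80}$, the theorem follows
on summing over $d$ and~$x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{LargeCor}]
Let $a'/q'$ be an approximation of $\alpha$ of height $B'\le2\sqrt N$. If it
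equals $a/q$, then $B'\ge q$. Otherwise,
\begin{equation}\label{twofrac}
1\le|aq'-a'q|\le q'|q\alpha-a|+q|q'\alpha-a'|
\le B'\Bigl(|q\alpha-a|+\frac qN\Bigr).
\end{equation}
In both cases $1/B'\le1/q+q/N$, and Theorem~\ref{Large} applies. A quadratic
irrational has bounded partial quotients, hence a convergent with
$q\asymp_\alpha\sqrt N$.
\end{proof}

\section{Approximations of small height via the zeros}

\begin{lem}\label{Small}
Let $\Theta\in[\frac12,1)$ be such that no Dirichlet $L$-function vanishes in
$\Re s>\Theta$. Put $\eta(\sigma)=\min(1,\frac{12}5(1-\sigma))$. When
$B\le2\sqrt N$, we have
\[
S(\alpha;N)\ll_{\ve,\Theta}\frac N{\varphi(q)(1+N|\beta|)\sqrt{\log N}}
+N^\ve\max_{1/2\le\sigma\le\Theta}N^\sigma B^{\eta(\sigma)-1/2}.
\]
\end{lem}

We rely on the density theorem of M.N.~Huxley \cite{Hu}: for $\sigma\ge1/2$ and
$T\ge1$, the $L$-functions modulo $q$ have altogether
$\lap(qT)^{12(1-\sigma)/5}$ zeros with real part at least $\sigma$ and imaginary
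part in $[-T,T]$. The contour is the one of Hooley and Huxley, see
K.~Ramachandra \cite{Ra}.

\begin{proof}
We may assume that $N$ is large and half an odd integer, and that
$\ve<(1-\Theta)/2$. Put $T=1+N|\beta|$, $U=[N^5]+\frac12$ and $s=\sigma+it$. By
\eqref{chars}, Perron's formula and partial summation, we have
\begin{equation}\label{perron}
S(\alpha;N)=\sum_{dk=q}\frac{b(d)}{\varphi(k)}\sum_{\chi\bmod k}
\frac{\tau(\overline\chi)\chi(a)}{2i\pi}
\int_{2-iU}^{2+iU}\frac{F(s,\chi)}{d^s}I(s)\,ds+\Ocal(1),
\end{equation}
where $I(s)=\int_0^Ne(\beta y)y^{s-1}dy$. With $T_x=1+x|\beta|$, the derivative
tests bound the part of $I(s)$ over $[x/2,x]$ by
$\Ocal(x^\sigma T_x^{-1/2}(1+|t|/T_x)^{-1})$. As $x/T_x\le N/T$ and $T_x\le T$,
we deduce that
\begin{equation}\label{boundI}
I(s)\ll_\ve\frac{N^\sigma}{\sqrt T\,(1+|t|/T)}\qquad(\tfrac12+\ve\le\sigma\le2).
\end{equation}

\step{The contour}
Call $\chi$ \emph{special} when it is principal or induced by~$\chi_4$. For an
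integer $n$ with $|n|<U$, let $\sigma_n(\chi)\in[\frac12,\Theta]$ be the maximum
of $1/2$ and of the real parts of the zeros of $L(s,\chi)L(s,\chi\chi_4)$ that
satisfy $|t-n|\le3$. Let $\mathcal R_\chi$ be the union of the rectangles
\[
\sigma_n(\chi)+\ve\le\sigma\le2,\qquad|t-n|\le1/2.
\]
By \eqref{square}, the function $F(s,\chi)$ continues analytically to
$\mathcal R_\chi$, which has to be cut along $[\sigma_0(\chi)+\ve,1]$ when
$\chi$ is special.

We bound it by Littlewood's argument. For $|t-n|\le1/2$, consider the logarithm
of $L(s,\chi)L(s,\chi\chi_4)$, this product being first multiplied by
$(s-1)/(s+1)$ when $\chi$ is special. It is holomorphic in the open disc of
centre $2+it$ and radius $2-\sigma_n$. It is $\Ocal(1)$ at radius $1/2$, and
$\Ocal_\ve(\log N)$ at radius $2-\sigma_n-\ve/2$ by the Borel--Carath\'eodory
theorem. By the three circles theorem, it is $\Ocal_\ve((\log N)^{1-c\ve})$ at
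radius $2-\sigma_n-\ve$, for some $c>0$. Hence $F(s,\chi)\lap1+|s-1|^{-1/2}$ on
$\mathcal R_\chi$.

We move each integral in \eqref{perron} to the rest of the boundary of
$\mathcal R_\chi$. The segments $|t|=U$ contribute $\Ocal(1)$ in all. For
$T'\ge T$, Huxley's theorem modulo $k$ and modulo $4k$, together with the
trivial bound, shows that $\lap(qT')^{\eta(\sigma)}$ couples $(\chi,n)$ satisfy
$|n|\le T'$ and $\sigma_n(\chi)\ge\sigma$. We also have
$d^{-\sigma}k^{-1/2}\le q^{-1/2}$. We split $\sigma$ in ranges of length
$1/\log N$ and $|n|$ dyadically. By \eqref{boundI}, the contribution of
everything but the cuts is
\[
\lap\frac{N^\ve}{\sqrt B}\max_{T'\ge T}\frac T{T'}
\max_{1/2\le\sigma\le\Theta}N^\sigma(qT')^{\eta(\sigma)}.
\]
As $\eta\le1$, the maximum is reached at $T'=T$. This is the second term of the
lemma, after renaming $\ve$.

\step{The cut}
The cut is the same for all the special characters, and we add their
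contributions before taking absolute values. Write $q=q_2q_*$ with $q_2$ a power
of $2$ and $q_*$ odd. Only the $d\equiv1[4]$ occur in \eqref{perron}. For them,
the formula for the Gauss sum of an induced character gives
\[
\sum_{\substack{\chi\bmod k\\\chi\text{ special}}}\tau(\overline\chi)\chi(a)
=\theta\,\mu(q_*/d),\qquad
\theta=\begin{cases}
\mu(q_2)&\text{when $q_2\neq4$},\\
2i\chi_4(aq_*)&\text{when $q_2=4$}.
\end{cases}
\]
For special $\chi$, we have $F(s,\chi)=\sum_{(m,k)=1}b(m)m^{-s}$. Recall that
the Ramanujan sum $c_{q_*}(n)$ equals $\mu(q_*/d)\varphi(q_*)/\varphi(q_*/d)$
when $(n,q_*)=d$. The special characters thus contribute $I(s)/(2i\pi)$ times
\[
\frac\theta{\varphi(q)}\sum_n\frac{b(n)c_{q_*}(n)}{n^s}
=\frac{\theta F(s)}{\varphi(q)}\sum_{d|q_*}\mu(q_*/d)b(d)d^{1-s}
\]
to the integrand. Let $s=1-\delta$ lie on the cut. The last sum is
multiplicative in $q_*$. Its factor at $p^\nu\|q_*$ is
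$p^{\nu\delta}-p^{(\nu-1)\delta}$ when $p\equiv1[4]$, and $\mu(p^\nu)$
otherwise, so its absolute value is at most $q^\delta$. We have
$F(s)\ll_\ve\delta^{-1/2}$ on either side of the cut by \eqref{square}, and a
small circle around $s=1$ contributes nothing in the limit. On splitting its
integral at $y=N/T$, we see that $I(1-\delta)\ll(N/T)^{1-\delta}$. Since
$B\ll\sqrt N$, the cut contributes
\[
\ll_\ve\frac N{\varphi(q)T}\int_0^{1/2}\Bigl(\frac BN\Bigr)^\delta\frac{d\delta}{\sqrt\delta}
\ll\frac N{\varphi(q)T\sqrt{\log N}}.\qedhere
\]
\end{proof}

\section{The whole circle. Proof of Theorem~\ref{Global}}
\label{ProofGlobal}

\begin{proof}[Proof of Theorem~\ref{Global}]
When $B\le N^{5/12}$, the function $\sigma\mapsto N^\sigma B^{\eta(\sigma)}$ is
non-decreasing. By \eqref{QRH}, we may use Lemma~\ref{Small} with $\Theta=7/8$,
and its maximum is $N^{7/8}B^{-1/5}$. When $B>N^{5/12}$, we have
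$N/\sqrt B\le N^{7/8}B^{-1/5}$ and Theorem~\ref{Large} is enough. The last
assertion is Lemma~\ref{Small} with $\Theta=1/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{GlobalCor}]
When $q\le\sqrt N$, we have $B\le2\sqrt N$ and Theorem~\ref{Global} applies
directly. Otherwise, we apply it to an approximation
$\alpha=\frac{a'}{q'}+\beta'$ with $q'\le\sqrt N$ and of height
$B'\le2\sqrt N$. As $q'\neq q$ and $|q\alpha-a|\le q/N$, the inequality
\eqref{twofrac} gives $B'\ge N/(2q)$. Therefore
\[
\frac1{\varphi(q')(1+N|\beta'|)}\ll\frac{\log\log3B'}{B'}
\ll\frac qN\log\log\frac{3N}q.\qedhere
\]
\end{proof}

\end{document}
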